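\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}

\begin{document}

\title{Wreath Decompositions with Growing Edge Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K_n^h$ be the complete $h$-uniform hypergraph on $n$ vertices. Baranyai and Katona conjectured that $K_n^h$ can always be decomposed into wreaths. This was recently proved for fixed $h$ and sufficiently large $n$. We prove the conjecture whenever $n\ge h^C$, where $C$ is an absolute constant. In the same range we show that the obvious divisibility conditions suffice for a decomposition into tight Hamiltonian cycles, or into Hamiltonian $\ell$-cycles. We also prove that the conjecture holds asymptotically with no restriction on $h$: for large $n$ and every $h<n$, there are edge-disjoint wreaths covering all but a fraction $n^{-c}$ of the edges of $K_n^h$, where $c>0$ is an absolute constant.
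\end{abstract}

\maketitle

\section{Introduction}

Let $V$ be a set of $n$ vertices and let $h<n$. An {\it $h$-uniform hypergraph} on $V$ is a family of $h$-subsets of $V$, called {\it edges}, and $K_n^h$ is the family of all of them. A hypergraph is {\it regular} if all vertices lie in the same number of edges. A {\it decomposition} is a partition of the edge set. Let $s\le h$ be a divisor of $n$. Given a cyclic order $x_0,\dots,x_{n-1}$ of $V$, the $n/s$ edges
$$\{x_{is},x_{is+1},\dots,x_{is+h-1}\},\qquad 0\le i<n/s,$$
form an {\it $s$-wreath}. A $1$-wreath is a {\it (tight) Hamiltonian cycle} and an $h$-wreath is a perfect matching. For $s<h\le n/2$, an $s$-wreath is also known as a {\it Hamiltonian $(h-s)$-cycle}. A {\it wreath} is an $s$-wreath with $s=\gcd(n,h)$. The starting point of the subject is the following theorem.

\begin{theorem}\textup{(Baranyai \cite{Bar})}\label{baranyai}
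If $h$ divides $n$, then $K_n^h$ can be decomposed into perfect matchings.
\end{theorem}

Baranyai and Katona conjectured that $K_n^h$ can be decomposed into wreaths for all $n$ and $h$ \cite{Bar,Kat}. For $h=2$ and odd $n$ this is Walecki's theorem \cite{Luc}. For $n=2h+1$ it follows from a theorem of M\"utze, Standke and Wiechert \cite{MSW}. Bahmanian \cite{Bah14} proved a relaxation proposed by Katona, in which the factors need only be regular and connected. An algebraic approach to the conjecture is given in \cite{PT}. Bailey and Stevens \cite{BS} made the analogous conjecture for tight Hamiltonian cycles, and K\"uhn and Osthus \cite{KO} made it for Hamiltonian $\ell$-cycles.

Very recently, Lang, Piga and Sanhueza-Matamala \cite{LPS}, Fan and Lu \cite{FL}, and Bahmanian \cite{Bah26} proved the wreath conjecture for fixed $h$ and all $n$ beyond an unspecified threshold $n_0(h)$. Independent work of Keevash and Staden is reported in \cite{LPS}. The papers \cite{LPS,Bah26} treat all $s$-wreaths. The earlier approximate decompositions, such as those in \cite{BF,JKS}, also concern fixed $h$.

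The conjecture, like Theorem \ref{baranyai}, is a statement about all $h$, so one wants to let $h$ grow with $n$. Our main result allows $h$ to be a power of $n$.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that the following holds for all $h\ge3$ and $n\ge h^C$. If $s\le h$ divides $n$, then $K_n^h$ can be decomposed into $s$-wreaths if and only if $n/s$ divides $\binom nh$.
\end{theorem}

Since $h\binom nh=n\binom{n-1}{h-1}$, the condition always holds for $s=\gcd(n,h)$. Also, the complements of the edges of a wreath form a wreath. Together with the classical cases $h\le2$, this gives the first of two consequences.

\begin{corollary}\label{wreathcor}
The wreath conjecture holds whenever $\min\{h,n-h\}\le n^{1/C}$.
\end{corollary}

\begin{corollary}
Let $h\ge3$, $1\le\ell<h$ and $n\ge h^C$. Then $K_n^h$ can be decomposed into Hamiltonian $\ell$-cycles if and only if $h-\ell$ divides $n$ and $n/(h-\ell)$ divides $\binom nh$.
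\end{corollary}

We do not settle the conjecture for the remaining values of $h$, but we prove it asymptotically for all of them.

\begin{theorem}\label{approx}
There is an absolute constant $c>0$ such that, for all sufficiently large $n$ and every $h<n$, some family of edge-disjoint wreaths covers at least $(1-n^{-c})\binom nh$ edges of $K_n^h$.
\end{theorem}

The proofs in \cite{FL,LPS} use general existence theorems for designs. We avoid these, because each step of our proof may lose only a factor polynomial in $h$. We cover most edges by long paths, close the paths up inside a sparse reserve, and absorb the unused part of the reserve with a switching network.

Several ingredients come from earlier work. Absorbing every admissible subset of a reserve is the scheme of Delcourt and Postle \cite{DP}. Exchanges of consecutive vertices are used in \cite{FL} to verify an integrality condition and to adjust weights. Routing networks are used for embedding problems in \cite{HMMP}, random walks are used for tight Euler tours in \cite{GJKO}, and the local lemma for random bijections is applied to wreaths in \cite{Bah26}. Our random processes are versions of R\"odl's nibble \cite{Rod}, with the equalizing waste of Alon, Kim and Spencer \cite{AKS}.

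Section \ref{prelim} contains the tools. Theorems \ref{main} and \ref{approx} are proved in Sections \ref{mainproof} and \ref{approxproof}.

Finally we fix some notation. A {\it window} of a sequence or cyclic sequence is a set of $h$ consecutive terms. A {\it path} is a sequence $x_1,\dots,x_r$ of $r\ge h$ distinct vertices. Its edges are its windows, and its {\it ends} are the tuples $(x_{h-1},\dots,x_1)$ and $(x_{r-h+2},\dots,x_r)$. A {\it forest} is a possibly empty set of vertex-disjoint paths. The {\it codegree} of an $(h-1)$-set is the number of edges containing it, and $\Delta(\cG)$ is the largest codegree in $\cG$. A Hamiltonian cycle has $\Delta\le2$. We write $S+x$ and $S-x$ for adding and removing an element, and $x=y\pm z$ for $|x-y|\le z$. Put
$$\mu_j=j!\,n^{h-j}/h!\qquad(0\le j\le h).$$
Then $\mu_h=1$, $\mu_0=n\mu_1$, $\mu_j\ge n/h$ for $j<h$, and
\begin{equation}\label{mu}
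\binom ij\,\mu_j\,\frac{(i-j)!}{n^{i-j}}=\mu_i\qquad(j\le i\le h).
\end{equation}

\section{Preliminaries}\label{prelim}

In this section $n$ is large and $5\le h\le n^{1/100}$. We begin with a form of Freedman's inequality.

\begin{lemma}\textup{(Freedman \cite{Fre})}\label{freedman}
Let $X_1,X_2,\dots\in[0,b]$ be revealed one at a time, and let $m_i$ be the expectation of $X_i$ given the past. If $\sum m_i\le M$ always, then
$$\PP\Big(\max_t\Big|\sum_{i\le t}(X_i-m_i)\Big|\ge\lambda\Big)\le2\exp\Big(-\frac{\lambda^2}{2b(M+\lambda)}\Big).$$
\end{lemma}

We often apply this to the relative decrements $X_i=1-Z_i/Z_{i-1}$ of a positive non-increasing sequence. Suppose that $b\le n^{-9/10}$ and $M\le n^{1/100}$, and take $\lambda=n^{-1/4}$. Then, with probability at least $1-\exp(-n^{1/3})$,
\begin{equation}\label{decay}
Z_t=(1\pm n^{-1/5})\,Z_0\exp\Big(-\sum_{i\le t}m_i\Big)\quad\mbox{for all }t.
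\end{equation}

Our constructions use {\it blanks}, which are later replaced by vertices. A {\it symbol} is a vertex or a blank. The blanks are divided into {\it groups}, and each group $P$ has a {\it list} $V_P\subset V$ with $|V_P|\ge|P|$. A {\it filling} consists of an injection $P\to V_P$ for each group. In a random filling these injections are uniform and independent.

An {\it atom} is a non-empty event that prescribes the values of some blanks. If it gives $b\in P$ the value $v$, we say that it {\it uses} the blank $b$ and the pair $(P,v)$. The {\it weight} of a multiset of atoms is the sum of their probabilities. The next lemma is the local lemma in the setting of Lu and Sz\'ekely \cite{LS}, combined with an observation from \cite{HSS}.

\begin{lemma}\label{lll}
Let some atoms, each using at most $2h$ blanks, be called bad. Suppose that the bad atoms using any given blank or pair have weight at most $\beta\le1/(100h)$. Then with positive probability no bad atom occurs.

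Moreover, let $\cE$ be a multiset of atoms of weight at most $m$, each using at most $h$ blanks, and let $t\ge12m$. Given that no bad atom occurs, the probability that $t$ members of $\cE$ occur, no two involving the same group, is at most $2^{-t}$.
\end{lemma}

\begin{proof}
The values prescribed by an atom $E$ can be imposed on a random filling one at a time, by transposing two elements of a list. The result is a random filling conditioned on $E$, and no occurring atom compatible with $E$ is destroyed. So conditioning on the failure of atoms compatible with $E$ does not increase $\PP(E)$.

An atom incompatible with $E$ uses a blank or pair that $E$ uses. If $E$ uses $j$ blanks, the product of $1-2\PP(E')$ over the bad atoms $E'$ incompatible with $E$ is therefore at least $e^{-8j\beta}$. This exceeds $1/2$ for $j\le2h$, so the lopsided local lemma applies. Its standard proof also shows that, given that no bad atom occurs, every atom $E$ using $j$ blanks has probability at most $e^{8j\beta}\PP(E)$. Applying this to intersections of $t$ independent members of $\cE$ gives the bound $(2m)^t/t!\le2^{-t}$.
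\end{proof}

A {\it template} is a set of at most $h$ symbols, fewer than $h$ of which are vertices. These vertices form its {\it fixed part}. A multiset of templates is {\it $\theta$-sparse} if every $J\subset V$ with $|J|<h$, including $J=\varnothing$, is the fixed part of at most $\theta\mu_{|J|}$ members.

\begin{lemma}\label{embed}
Let $1\le d\le n^{1/4}$ and $n^{-1/2}\le\theta\le1/(400dh^2)$, and put $\theta'=30dh^2\theta$. Consider a $\theta$-sparse multiset of templates in which the members of size $h$ are distinct and each blank lies in at most $d$ members. Let $\Delta(\cF)\le\theta n$. Then the blanks can be replaced by vertices so that
\begin{itemize}
\item[(i)] no template receives a vertex twice;
\item[(ii)] the templates of size $h$ become distinct edges outside $\cF$, forming a hypergraph with $\Delta\le\theta'n$;
\item[(iii)] the smaller templates become a $\theta'$-sparse multiset.
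\end{itemize}
\end{lemma}

\begin{proof}
Make each blank a group with list $V$. By (\ref{mu}), the expected number of templates of size $i$ that become a given $i$-set is at most $h\theta\mu_i$.

There are three kinds of bad atoms: two symbols of a template become equal, a template becomes an edge of $\cF$, or two templates become the same $h$-set. At a given blank, the first two kinds have weight at most $dh/n$ and $d\theta$.

For the third kind, fix a template $W$ of size $h$. The templates sharing no blank with $W$ contribute at most $h\theta$. At most $dh$ templates share a blank with $W$. Such a template contributes nothing if it has the same blanks as $W$, since then its fixed part is different. Otherwise some blank lies in just one of the two templates, and the contribution is at most $h/n$. Hence Lemma \ref{lll} applies with $\beta=4dh\theta$.

Fix an $i$-set with $i<h$, and let $t=\lceil12h\theta\mu_i\rceil\ge n^{1/2}$. If more than $\theta'\mu_i\ge(dh+1)t$ templates become this set, then $t$ of them have pairwise disjoint sets of blanks. This has conditional probability at most $2^{-t}$. The same argument bounds each codegree, whose unconditional expectation is at most $h\theta n$. A union bound finishes the proof.
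\end{proof}

A {\it row} is a cyclic sequence of $n$ distinct symbols, with its own groups of blanks, such that $|V_P|=|P|$ for each group and the lists partition the vertices missing from the row. Every filling turns a row into a Hamiltonian cycle. A window is {\it open} if it contains a blank. Given a family of rows, the {\it load} of an $h$-set $S$ is the expected number of open windows that become $S$ in a random filling.

\begin{lemma}\label{rows}
Let $n^{-1/2}\le\theta\le1/(400h^2)$, and consider a family of rows in which all loads are at most $\theta$. Suppose that for each row and each of its lists $V_P$ we have $|V_P|\ge2h$ and $\Delta(\cF)\le\theta|V_P|$, and that at most $\theta|V_P|$ windows of the row contain exactly one blank. Then in some filling the open windows become distinct edges outside $\cF$, forming a hypergraph with $\Delta\le26\theta n$.
\end{lemma}

\begin{proof}
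An atom is bad if it makes open windows of two different rows equal, or puts an open window in $\cF$. Whatever values an open window receives, the expected number of open windows of other rows equal to it is at most $\theta$. Each blank lies in $h$ windows, and $\sum_{b\in P}\PP(b\mapsto v)=1$ for $v\in V_P$. So atoms of the first kind have weight at most $h\theta$ at each blank or pair.

Exposing one blank last shows that an open window falls in $\cF$ with probability at most $2\theta$. This remains true given $b\mapsto v$, provided that the window has a blank other than $b$. Windows with a single blank contribute at most $\theta$ to the weight at $(P,v)$. Thus Lemma \ref{lll} applies with $\beta=4h\theta$.

By the second part of that lemma and a union bound, we may also require that each $(h-1)$-set lies in open windows of fewer than $\lceil12\theta n\rceil$ rows. Each row contributes at most $2$ to its codegree.
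\end{proof}

We also need superconcentrators of linear size.

\begin{lemma}\label{super}
Let two disjoint finite sets of inputs and outputs be given, and call their $m$ members terminals. There is a simple acyclic digraph on $O(m)$ vertices, including the terminals, such that
\begin{itemize}
\item[(i)] any set of inputs can be joined to any equally large set of outputs by vertex-disjoint directed paths;
\item[(ii)] each input is incident with just one arc, which leaves it, each output is incident with just one arc, which enters it, and no two terminals are adjacent;
\item[(iii)] every other vertex is adjacent to at most one terminal, and its in-degree and out-degree are at most $2$ and not both equal to $2$.
\end{itemize}
\end{lemma}

\begin{proof}
For equally many inputs and outputs, there is an acyclic digraph with $O(m)$ arcs satisfying (i) \cite{Pip}. Take one with enough inputs and outputs, and attach our terminals to them by pendant arcs. Replace each old vertex by a binary in-tree and a binary out-tree whose roots are joined by an arc. Then subdivide all arcs.
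\end{proof}

\section{Proof of the Main Theorem}\label{mainproof}

The condition in Theorem \ref{main} is necessary, because an $s$-wreath has $n/s$ edges. For sufficiency we prove a stronger statement.

\begin{theorem}\label{strong}
There is an absolute constant $C$ such that the following holds for $h\ge3$ and $n\ge h^C$. Let $\cG=K_n^h\setminus\cF$ be regular, with $\Delta(\cF)\le n/h^C$. If $n$ divides $|\cG|$, then $\cG$ can be decomposed into Hamiltonian cycles.
\end{theorem}

\begin{remark}
Theorem \ref{main} follows, after increasing $C$ by one, by the reduction in \cite[Section 2]{LPS}. Let $g=\gcd(s,h)$ and $\binom nh=Nn/s$. Since $Nh/s=\binom{n-1}{h-1}$, the number $s/g$ divides $N$. So $\binom nh$ is a multiple of $n/g$.

A Hamiltonian cycle splits into $g$ regular $g$-wreaths, each with $n/g$ edges. Let $\cF$ be the union of just enough of these to make $|K_n^h\setminus\cF|$ a multiple of $n$. Then $\Delta(\cF)\le2$, and Theorem \ref{strong} applies. Finally, every Hamiltonian cycle and every $g$-wreath splits into $s$-wreaths.
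\end{remark}

For each fixed $h\ge3$, the conclusion of Theorem \ref{strong} is known when $n\ge n_h$ and $\Delta(\cF)\le\gamma_hn$, for some $n_h$ and $\gamma_h>0$ \cite[Theorem 3.1]{Bah26}, \cite[Theorem 1.2]{FL}. We use this only for $h=3,4$, and from now on we assume that $h\ge5$.

Let $Q=h^{C_0}$, where $C_0$ is a large absolute integer, and take $C$ large in terms of $C_0$. The constants implied by $O(\cdot)$ are absolute and do not depend on $C_0$ or $C$. We may therefore assume that every factor $h^{O(1)}$ below is at most $Q^{1/100}$, and that every factor $Q^{O(1)}$ is at most $n^{1/100}$.

Choose a coloring $\chi=(\chi_1,\chi_2):V\to\mathbb Z_Q^2$ whose classes differ in size by at most one. The {\it reserve} is
$$\cR=\Big\{S\in\cG:\ \sum_{x\in S}\chi_1(x)=0\ \mbox{ or }\ \sum_{x\in S}\chi_2(x)=0\Big\}.$$
Clearly $\Delta(\cR)\le3n/Q$.

\subsection{Completing forests}

For a forest $\cP$, let $U(\cP)$ be the set of vertices it misses. For $Q^{-13}\le\eta\le1$, call $\cP$ {\it $\eta$-balanced} if it has at most $\eta n/Q^4$ paths and $U(\cP)$ has $(1\pm Q^{-4})\eta n/Q^2$ vertices of each color.

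\begin{lemma}\label{complete}
Let a bounded number of random forests $\cP_1,\cP_2,\dots$ be generated one at a time, where the past determines when to stop. Let $\cP_i$ be $\eta_i$-balanced, with $\eta_i$ determined by the past. Write $U_i=U(\cP_i)$, and write $\PP_i$ for probability given the past. Suppose that, for every set $Y$ of at most $h$ vertices and every $(h-1)$-tuple $A$, we always have
\begin{align}
\sum_i\eta_i^{1-|Y|}\,\PP_i(Y\subset U_i)&\le Q^{-4}\mu_1,\label{c1}\\
\sum_i\eta_i^{-|Y|}\,\PP_i(A\mbox{ is an end in }\cP_i,\ Y\subset U_i)&\le Q^{-4}n/h!.\label{c2}
\end{align}
Then, with probability at least $1-1/n$, the forests extend to Hamiltonian cycles in such a way that all added edges are distinct and lie in $\cR$.
\end{lemma}

\begin{proof}
As soon as a forest appears, we turn it into a row. Write $\eta=\eta_i$. Arrange the paths around a cycle, separated by gaps of blanks whose lengths are as equal as possible. Extend each gap by the two adjacent ends, and regard the extended gaps as separate sequences. Each open window lies in exactly one of them.

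Cover each extended gap by intervals, alternately of type $1$ and type $2$, so that consecutive intervals share exactly $h-1$ positions. The first and last are {\it end intervals}, and have type $1$ and length $6h$. The others have lengths between $6h$ and $8h$. If the forest is empty, cover the whole cycle by an even number of intervals of the latter kind. Every open window lies inside an interval and meets at most one interval of each type.

\smallskip\noindent{\it Labels.}
We label the positions by elements of $\mathbb Z_Q^2$. A vertex is labeled by its color. On an interval of type $a$, we require that the $a$th coordinates of any $h$ consecutive labels sum to zero. Any $h-1$ consecutive values can be chosen freely and determine the others. On an end interval these coordinates are thus determined by the end. On every other interval, choose them uniformly and independently subject to the requirement. Choose all remaining coordinates uniformly and independently.

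If the colors of the ends were also uniform and independent, then the first $h-1$ labels of any open window would be uniform and independent. In that case,
\begin{equation}\label{flat}
\mbox{each labeling of an open window would have probability at most }Q^{2-2h}.
\end{equation}
For a window that meets no end interval, (\ref{flat}) holds without this assumption.

Call the $3h$th position of each interval other than an end interval a {\it spare} of that interval's type. Its other coordinate can be changed without violating any requirement. A window contains at most one spare, and contains none if it meets an end interval.

Only $O(h\eta n/Q^4)$ blanks lie in end intervals. All other blanks have uniform labels, and each independent choice affects at most $8h$ labels. By Chebyshev's inequality, the following two statements hold together with probability at least $1/2$.
\begin{itemize}
\item Summed over all colors, the absolute differences between the number of blanks with that label and the number of vertices of $U_i$ with that color total at most $\eta n/Q^3$.
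\item There are at least $\eta n/(20hQ^2)>\eta n/Q^3$ spares of each type and label.
\end{itemize}
Condition on this event. To move one unit of surplus from $(a,b)$ to $(a',b')$, relabel a spare of type $1$ from $(a,b)$ to $(a,b')$, and a spare of type $2$ from $(a,b')$ to $(a',b')$. There are enough spares to remove all differences.

The blanks with a given label now form a group, whose list consists of the vertices of $U_i$ of that color. In every filling, each open window becomes an edge of $\cR\cup\cF$.

\smallskip\noindent{\it Loads.}
Fix an $h$-set $S$, and let $\lambda_i$ be the contribution of the $i$th row to its load. We bound the sum of the expectations of the $\lambda_i$ given the past. Any $j\le h$ blanks of row $i$ receive specified vertices with probability at most $2(Q^2/(\eta_in))^j$. This probability is zero unless the vertices lie in $U_i$ and their colors match the labels.

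At most $2\eta_in$ open windows meet no end interval. The conditioning costs a factor $2$ and the spare costs a factor $Q$, so each final labeling of such a window has probability at most $2Q^{3-2h}$. By (\ref{c1}), these windows contribute at most
$$\sum_i2\eta_in\cdot\PP_i(S\subset U_i)\cdot h!\cdot2Q^{3-2h}\cdot2\Big(\frac{Q^2}{\eta_in}\Big)^h\le\frac8Q.$$

An open window meeting the interval of an end $A$ has one of $6h$ positions relative to $A$. Fix such a position, read the window away from the path, and suppose that it starts with the last $j\ge0$ vertices of $A$. Fix an ordering $y_1,\dots,y_h$ of $S$.

For $A$ finishing with $y_1,\dots,y_j$, let $q(A)$ be the probability, before conditioning, that the blanks of the window have labels $\chi(y_{j+1}),\dots,\chi(y_h)$. It depends only on the colors of $A$. By (\ref{flat}), its average over the colors of the first $h-1-j$ entries of $A$ is at most $Q^{2-2(h-j)}$. Hence $\sum_Aq(A)\le2n^{h-1-j}Q^{2-2(h-j)}$. Apply (\ref{c2}) with $Y=\{y_{j+1},\dots,y_h\}$, and sum over the orderings of $S$. This position contributes at most
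$$h!\cdot\frac{Q^{-4}n}{h!}\cdot2\cdot2n^{h-1-j}Q^{2-2(h-j)}\cdot2\Big(\frac{Q^2}n\Big)^{h-j}=\frac8{Q^2}.$$
The conditional expectations therefore sum to at most $9/Q$.

Every list has at least $n^{0.99}$ members. In one row, at most $h^2$ open windows have a non-empty fixed part contained in $S$, and each becomes $S$ with probability at most $hn^{-0.99}$. A window consisting of blanks becomes $S$ with probability at most $n^{-4}$. So $\lambda_i\le n^{-1/2}$. By Lemma \ref{freedman} and a union bound, all loads are at most $Q^{-1/2}$ with probability at least $1-1/n$.

Row $i$ has at most $2\eta_in/Q^4$ windows with exactly one blank, and its lists have size at least $\eta_in/(2Q^2)$. Lemma \ref{rows}, with $\theta=Q^{-1/2}$, now gives the required cycles.
\end{proof}

\subsection{The absorber}

\begin{lemma}\label{absorb}
For every $\cB\subset\cR$ there is a union $\cA$ of edge-disjoint Hamiltonian cycles, with $\cR\setminus\cB\subset\cA\subset\cG\setminus\cB$ and $\Delta(\cA)\le n/4$, which has the following property. If $\cX\subset\cR$ has the same degree as $\cB$ at every vertex, then $(\cA\cup\cB)\setminus\cX$ can be decomposed into Hamiltonian cycles.
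\end{lemma}

\begin{proof}
A {\it network} is a digraph whose {\it nodes} are $h$-sets of symbols, and in which each arc leads from some $S$ to $S-x+y$ with $x\in S$ and $y\notin S$. Such an arc has {\it type} $(x,y)$. We require that at most two arcs leave each node, and that if two do, their types involve four distinct symbols.

Give each arc its own sequence of $h-1$ new blanks, its {\it handle}. A node $S$ with one outgoing arc, of type $(x,y)$ and handle $L$, has the {\it host}
$$M,\,x\mid y,\,L.$$
If $S$ has a second outgoing arc, of type $(u,v)$ and handle $L'$, its host is instead
$$L',\,v\mid u,\,M,\,x\mid y,\,L.$$
In both cases $M$ lists the other symbols of $S$. A bar is a {\it switch}, and to {\it flip} it is to exchange the two symbols beside it. Flipping only the switch $x\mid y$ replaces the windows $S$ and $L+y$ by $S-x+y$ and $L+x$, and changes no other window.

Two arcs of opposite types $(x,y)$ and $(y,x)$, with handles $L$ and $L'$, may be {\it linked}. Each arc is in at most one link. The link has the host
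$$L,\,x\mid y,\,L',$$
where each handle is ordered so that the blank farthest from the switch in its original host is now nearest. If the switches of the two arcs and of the link are all flipped, then the windows $L+x$, $L+y$, $L'+x$, $L'+y$ just change hosts.

Call a set of arcs {\it admissible} if it is a union of vertex-disjoint directed paths and cycles, and each of its arcs is linked to another of its arcs. We have shown:
\begin{itemize}
\item[($*$)] Flipping the switches of an admissible set and of its links changes the multiset of all windows only by deleting the first node and adding the last node of each of its paths.
\end{itemize}

A window of an unflipped host is {\it passive} if it contains both symbols of a switch. A passive window is {\it inner} if it meets no handle, so there is one inner window for each arc. The {\it places} are the nodes, the passive windows, and the two sets $L+x$ and $L+y$ of each arc.

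If the nodes and inner windows are pairwise distinct, then so are all places. Indeed, every other place meets a handle $L$, which lies only in the host of its arc and in at most one link host. No passive window contains all of $L$. A passive window of the link that meets both handles lies in no other host. The remaining passive window of the link that meets $L$ is $L+x+y$ with the farthest blank removed, and this blank differs in the two hosts.

The {\it core} of the host of a node is obtained by deleting the handles. The {\it pieces} of a host or core are its pairs of symbols, and its non-empty sets of fewer than $h$ consecutive symbols before or after one flip. In this proof, {\it sparse} means $(h^{O(1)}/Q)$-sparse, and a hypergraph is {\it thin} if it has $\Delta\le h^{O(1)}n/Q$.

\smallskip\noindent{\it Step 1: the main network.}
Apply Lemma \ref{super} with inputs $\cR\setminus\cB$ and outputs $\cB$. Order each edge of $\cR$ at random, and replace every other vertex of the digraph by a sequence of $h$ new blanks. Replace an arc from $(a_1,\dots,a_h)$ to $(b_1,\dots,b_h)$ by the directed path with nodes
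$$\{b_1,\dots,b_i,a_{i+1},\dots,a_h\},\qquad0\le i\le h.$$
For a second arc leaving the same vertex, reverse the order of the $a_i$. List the sequences $M$ by a fixed rule depending only on the indices.

The intermediate nodes and inner windows of such a path contain symbols from both of its endpoints. By Lemma \ref{super}(ii) and (iii), they determine the path. The inner window of its $i$th arc contains both $a_i$ and $b_i$ and no other such pair, while a node contains no such pair. So the nodes and inner windows are distinct.

Take as templates the non-terminal nodes, the inner windows, and the pieces of each core. There are $h^{O(1)}|\cR|$ of them, and each blank lies in $h^{O(1)}$. Each terminal supplies the fixed parts of $h^{O(1)}$ templates, and each of these fixed parts is a uniformly random subset of the terminal of a given size. For $j<h$, a $j$-set lies in at most
$$\Delta(\cR)\,n^{h-j-1}/(h-j)!\le\frac3Q\binom hj\mu_j$$
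terminals. So it is the fixed part of at most $h^{O(1)}\mu_j/Q$ templates on average. By Lemma \ref{freedman} and a union bound, we can fix the orders so that the templates are sparse.

Fill their blanks by Lemma \ref{embed}, avoiding $\cF\cup\cR$. The nodes and inner windows become distinct edges of a thin hypergraph, and the pieces of the cores form a sparse multiset. In particular, every type is now a pair of distinct vertices, and occurs at most $m=h^{O(1)}\mu_2/Q$ times. Since $h\ge5$, we have $\mu_2\ge n^3/60$, and so we may assume that $m\ge n^2$.

\smallskip\noindent{\it Step 2: triangles and links.}
For each cyclically ordered triple $(x,y,z)$ of distinct vertices, add $\lceil4m/n\rceil$ {\it triangles}
$$D+x\to D+y\to D+z\to D+x,$$
each with its own set $D$ of $h-1$ new blanks. Every type now occurs $O(m)$ times.

For each pair of vertices, named $x,y$ in either order, apply Lemma \ref{super} with the arcs of type $(x,y)$ as inputs and those of type $(y,x)$ as outputs. Call the resulting digraph $\Gamma_{xy}$. For each non-terminal vertex of $\Gamma_{xy}$ with in-degree at most one, add to the network a {\it splitter}. This consists of the cycle
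$$D+x+u\to D+x+v\to D+y+v\to D+y+u\to D+x+u$$
and the chord $D+x+u\to D+y+u$, where $u,v$ and the $h-2$ members of $D$ are new blanks. Link its arcs of types $(u,v)$ and $(v,u)$.

A splitter has one arc of type $(y,x)$ and two of type $(x,y)$. Each of its two directed cycles contains the first of these arcs and one of the other two, and contains both or neither of the linked arcs. For a vertex of in-degree two, add a splitter with $x$ and $y$ interchanged. For each arc of $\Gamma_{xy}$, link an arc of type $(x,y)$ belonging to its initial vertex with an arc of type $(y,x)$ belonging to its final vertex, using no arc twice. Here a terminal is itself the arc belonging to it.

In all hosts of new nodes, start $M$ with the same blank of $D$, and let $D'$ be the rest of $D$. The inner windows of a triangle are $D'+x+y$, $D'+y+z$ and $D'+z+x$. Those of a splitter are
$$D+x+y,\quad D+u+v,\quad D'+x+y+v,\quad D'+y+u+v,\quad D'+x+y+u.$$
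Thus all nodes and inner windows are distinct, and hence so are all places.

Now take as templates the places that contain a blank, and the pieces of each host. Each blank lies in $h^{O(1)}$ of them. For a host from Step 1, the fixed part of each template is empty or is a piece of its core, and each piece serves $h^{O(1)}$ templates. Every other host belongs to a pair $\{x,y\}$ and contains no further vertex, and $O(m)$ hosts belong to each pair. As $n\mu_2=2\mu_1$ and $n\mu_1=\mu_0$, the templates are sparse.

Apply Lemma \ref{embed}, avoiding $\cF$ and the places already filled. All hosts become paths, whose pieces form a sparse multiset. All places become distinct edges of a thin subhypergraph of $\cG$.

\smallskip\noindent{\it Step 3: Hamiltonian cycles.}
Each vertex lies in at most $h^{O(1)}\mu_1/Q$ hosts. So the hosts can be divided greedily into at most $h^{O(1)}\mu_1/Q$ forests, each with at most $n/h^{11}$ paths. Make each forest a row, with gaps of length at least $h$ and a single group of blanks.

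The fixed part of an open window is empty or is an initial or final piece of a host. Hence these fixed parts form a sparse multiset. A window with fixed part $J$ becomes a given $h$-set containing $J$ with probability at most $2(h-|J|)!/n^{h-|J|}$. By (\ref{mu}), all loads are at most $h^{O(1)}/Q$.

Apply Lemma \ref{rows} with $\theta=h^{-10}$, avoiding $\cF$ and all places. We obtain edge-disjoint Hamiltonian cycles whose union $\cA$ has $\Delta(\cA)\le n/4$. Inputs of the main network have hosts and outputs do not, so $\cA\cap\cR=\cR\setminus\cB$. No flip changes the first or last $h-1$ vertices of a host. So flips leave the formerly open windows unchanged, and turn Hamiltonian cycles into Hamiltonian cycles.

\smallskip\noindent{\it Step 4: absorption.}
Let $\cX$ be as in the statement. Then $|\cX|=|\cB|$. Select vertex-disjoint paths in the main network from $\cX\setminus\cB$ to $\cB\setminus\cX$. Let $f(x,y)$ be the number of selected arcs of type $(y,x)$ minus the number of type $(x,y)$. Then $|f|\le m$. Since $\cX$ and $\cB$ have the same degrees, $\sum_yf(x,y)=0$ for every $x$. In other words, $f$ is an integer circulation on $V$.

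Give each triple, oriented as $(x,y,z)$, the coefficient $(f(x,y)+f(y,z)+f(z,x))/n$. With these coefficients, the unit circulations around the triples sum to $f$. Round each coefficient towards zero. The error is an integer circulation $f'$ with $|f'|\le n$. Fix a vertex $z_0$, and add $f'(x,y)$ to the coefficient of $(x,y,z_0)$ for each pair $\{x,y\}$ avoiding $z_0$. The error is now a circulation supported on a star, so it vanishes. Thus $f$ is an integer combination of unit circulations around triples, with coefficients of absolute value at most $3m/n+n\le4m/n$.

Select the corresponding triangles, reversing the orientation for negative coefficients. For each pair, equally many selected arcs now have types $(x,y)$ and $(y,x)$. Join these terminals by vertex-disjoint paths in $\Gamma_{xy}$. In each splitter on such a path, select the cycle containing the two arcs whose links the path uses.

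The selected arcs form an admissible set. By ($*$), flipping turns the cycles of Step 3 into a decomposition of
$$\big(\cA\setminus(\cX\setminus\cB)\big)\cup(\cB\setminus\cX)=(\cA\cup\cB)\setminus\cX.\qedhere$$
\end{proof}

\subsection{Long paths}

For the rest of this section let
$$\eta=Q^{-13},\qquad r=Q^{18},\qquad\delta=Q^{-25}.$$
Call an $h$-uniform hypergraph $\cH$ on $V$ {\it even} if all its codegrees are at least $\eta n/4$ and all its vertex degrees are $(1\pm\delta/4)h|\cH|/n$. Then $|\cH|\ge\eta\mu_0/8$. In part (i) below, the error is much smaller than $\delta$. This is what allows the lemma to be iterated.

\begin{lemma}\label{forest}
There is a number $\alpha\in[n/2,n]$ such that every even hypergraph $\cH$ contains a random forest $\cP$ with the following properties. It is always $\eta$-balanced and has at least $(1-2\eta)n$ edges. Moreover, for all $e\in\cH$, all sets $Y$ of at most $h$ vertices and all $(h-1)$-tuples $A$,
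\begin{itemize}
\item[(i)] $\PP(e\mbox{ is an edge of }\cP)=(1\pm n^{-1/2})\,\alpha/|\cH|$;
\item[(ii)] $\PP(Y\subset U(\cP))=O(\eta^{|Y|})$;
\item[(iii)] $\PP(A\mbox{ is an end in }\cP,\ Y\subset U(\cP))=O(Q^{-5}\eta^{|Y|}n^{2-h})$.
\end{itemize}
\end{lemma}

\begin{proof}
We construct sets $V=V_0\supset V_1\supset\dots\supset V_T$, where $T=\lceil n\log(1/\eta)\rceil$. Put $u_t=(1-1/n)^t$.

We follow three kinds of families of $j$-sets: the link $\{e-x:x\in e\in\cH\}$ of each vertex $x$, with $j=h-1$; the vertices extending a given $(h-1)$-set to an edge, with $j=1$; and each color class, with $j=1$. Each such family $\cE$ has at least $n^j/(j!\,Q^{14})$ members. Call $V_t$ {\it typical} if it contains $(1\pm\delta/4)u_t^j|\cE|$ members of each family.

\smallskip\noindent{\it One step.}
Suppose that $V_0,\dots,V_t$ are typical. Write $d(\cdot)$ for codegrees in $\cH[V_t]$. They are at least $d_0=\eta^2n/8$. A {\it walk} is a sequence $x_1,\dots,x_r$ in $V_t$ all of whose windows are edges of $\cH$. Give it the mass
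$$\frac{w_t}{h!}\prod_{i=2}^{r-h+1}\frac1{d(x_i,\dots,x_{i+h-2})},\qquad\mbox{where}\quad w_t=\frac1{(1+\delta)\,r\,u_t^{h-1}|\cH|}.$$
Summing from the two ends shows that the walks with a given ordered edge in a given position have total mass exactly $w_t/h!$. Given that window, the walk is generated outwards, each new vertex being uniform among at least $d_0$ choices. Thus all but a fraction $r^2/d_0$ of this mass belongs to paths.

The walks with $x_i=x$ have mass $w_t/h$ times the degree of $x$ in $\cH[V_t]$, which equals $(1\pm\delta/4)^2/((1+\delta)rn)$. So the paths through any $x\in V_t$ have total mass between $(1-3\delta)/n$ and $1/n$.

The walks with two prescribed vertices in two given positions have mass at most $1/(rnd_0)$. To see this, generate the walk from its first window, or from its last window if both positions lie in the first. Hence the paths through two given vertices have mass at most $r/(nd_0)=Q^{O(1)}/n^2$.

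We now take at most one action. Each path is {\it chosen} with probability equal to its mass. Each $x\in V_t$ is {\it discarded} with probability $1/n$ minus the mass of the paths through it, which is at most $3\delta/n$. These probabilities sum to at most one. Obtain $V_{t+1}$ by removing the chosen path or the discarded vertex. Once some set has failed to be typical, use the same rule with all masses equal to zero.

In every step, each remaining vertex is removed with probability exactly $1/n$. By inclusion--exclusion, any $j\le2h$ given vertices of $V_t$ all survive the step with probability
\begin{equation}\label{survive}
1-j/n\pm Q^{O(1)}/n^2=(1-1/n)^j\,(1\pm Q^{O(1)}/n^2).
\end{equation}

\smallskip\noindent{\it Concentration.}
Let $Z_t$ count the members of one of our families inside $V_t$, and stop it at the first set that is not typical. One step decreases $Z_t$ by at most $r\binom{|V_t|}{j-1}$. Since $|V_t|\le(1+\delta)u_tn$, this is at most $Q^{O(1)}Z_t/n$. The expected relative decrement is given by (\ref{survive}). By (\ref{decay}) and a union bound, all $V_t$ are typical with very high probability. By Lemma \ref{freedman}, we may also require that at most $4\delta T$ vertices are discarded. Call this event {\it success}. It fails with probability at most $\exp(-n^{1/4})$.

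Let $\cP$ consist of the chosen paths, conditioned on success. Then $U(\cP)$ consists of $V_T$ and at most $Q^{-24}n$ discarded vertices, and $\cP$ has at most $n/r$ paths. So $\cP$ is $\eta$-balanced and has at least $(1-2\eta)n$ edges. The probability of failure is negligible in all the estimates that follow.

\smallskip\noindent{\it The three estimates.}
By (\ref{survive}), $\PP(e\subset V_t)=(1\pm Q^{O(1)}/n)u_t^h$. An edge is used at most once. So $e$ is used with probability
$$(1\pm n^{-1/2})\sum_{t<T}(r-h+1)w_tu_t^h.$$
This is (i), with $\alpha=\frac{r-h+1}{(1+\delta)r}\sum_{t<T}u_t$.

For (ii), specify the set $J\subset Y$ of vertices that are discarded, and the steps at which this happens. Each of these steps contributes a factor at most $3\delta/n$. In all other steps $Y\setminus J$ must survive. By (\ref{survive}), the total probability is
$$O\Big(\sum_{J\subset Y}(3\delta T/n)^{|J|}\eta^{|Y|-|J|}\Big)=O(\eta^{|Y|}),$$
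because $3\delta T/n\le\eta/h$.

For (iii), specify also the step $t$ at which the path with end $A$ is chosen, and its first or last edge $e$ containing that end. There are at most $n$ choices for $e$, and it must be disjoint from $Y$. The vertices of $e$ must survive until step $t$, and that step contributes at most $2w_t/h!$. This multiplies the previous bound by
$$O\Big(n\sum_{t<T}u_t^h\,w_t/h!\Big)=O\Big(\frac{n^2}{h!\,r|\cH|}\Big)=O(Q^{-5}n^{2-h}).\qedhere$$
\end{proof}

\subsection{The decomposition}

\begin{proof}[Proof of Theorem \ref{strong}]
Let $N_0=\lfloor Q^{-5}\mu_1\rfloor$. Lemma \ref{complete}, applied to $N_0$ empty forests, gives a union $\cB\subset\cR$ of $N_0$ edge-disjoint Hamiltonian cycles. Take $\cA$ from Lemma \ref{absorb}, and let $\cH_0=\cG\setminus(\cA\cup\cB)$. Then $\cH_0$ is regular and disjoint from $\cR$, and its codegrees are at least $n/2$. Also, $N=|\cH_0|/n$ is an integer, and $N\le\mu_1$.

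Obtain $\cH_{i+1}$ from $\cH_i$ by deleting the edges of a forest given by Lemma \ref{forest}. Put $\Lambda_i=\sum_{j<i}\alpha/|\cH_j|$. Stop when $\Lambda_i\ge\log(1/\eta)$ or when $\cH_i$ is not even.

Let $Z_i$ be the number of edges of $\cH_i$ containing a fixed set of size $0$, $1$ or $h-1$. A forest decreases it by at most $n$, $h$ or $2$, respectively. So the relative decrement is at most $Q^{O(1)}/n$. By Lemma \ref{forest}(i), its conditional expectation is $(1\pm n^{-1/2})\alpha/|\cH_i|$. By (\ref{decay}), with probability at least $1-1/n$,
\begin{equation}\label{track}
Z_i=(1\pm2n^{-1/5})\,Z_0\,e^{-\Lambda_i}
\end{equation}
for all these sets and all $i$. If this fails, we generate no further forests.

Assume that (\ref{track}) holds. Then every $\cH_i$ is even, and the process stops after $N_1$ forests with $e^{-\Lambda_{N_1}}=(1\pm1/n)\eta$. The remaining hypergraph $\cH'$ has at most $2\eta Nn$ edges, vertex degrees at most $2\eta h\mu_1$, and $\Delta(\cH')\le2\eta n$. Each forest has between $(1-2\eta)n$ and $n$ edges, so $N_1=(1\pm3\eta)N$. Therefore
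$$N_2=N+N_0-N_1$$
lies between $N_0/2$ and $2N_0$.

Since $N_2>2\eta h^2\mu_1+3\eta Q^7\mu_1$, we can divide $\cH'$ greedily into $N_2$ possibly empty matchings, each with at most $n/Q^7$ edges. Taking these matchings in turn, order each of their edges uniformly at random. This gives $N_2$ further forests, all $1$-balanced.

We check the hypotheses of Lemma \ref{complete} for the whole sequence of forests. The first process always produces at most $2\mu_1$ of them. By Lemma \ref{forest}(ii), the left side of (\ref{c1}) is at most $O(\eta\mu_1)+2N_0\le Q^{-4}\mu_1$. A randomly ordered edge has a given end with probability at most $2/h!$. So by Lemma \ref{forest}(iii), the left side of (\ref{c2}) is at most
$$O(Q^{-5}\mu_1n^{2-h})+4\eta n/h!\le Q^{-4}n/h!.$$

Hence, with positive probability, we obtain $N+N_0$ edge-disjoint Hamiltonian cycles whose union is $\cH_0\cup\cX$ for some $\cX\subset\cR$. Every vertex has degree $h(N+N_0)-hN=hN_0$ in $\cX$, as it does in $\cB$. The edges of $\cG$ not yet covered are those of $(\cA\cup\cB)\setminus\cX$, and Lemma \ref{absorb} decomposes them.
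\end{proof}

\section{Proof of the Asymptotic Theorem}\label{approxproof}

By complementation we may assume that $h\le n/2$. Corollary \ref{wreathcor} covers $h\le n^{1/C}$, and Theorem \ref{baranyai} covers $n=2h$.

Let $n=2h+1$, and join two $h$-sets when they are disjoint. By \cite[Theorem 4]{MSW}, the vertices of this graph can be partitioned into cycles of length $n$. Each such cycle is a wreath. Indeed, label each of its edges by the element missing from both ends. Since $n$ is odd, every element occurs as a label, and hence occurs exactly once. Listing every second label gives the required cyclic order.

So assume that $n$ is large and $n^{1/C}<h\le n/2-1$. Put
$$v=\binom nh,\qquad\rho=n/\gcd(n,h),\qquad\kappa=h^{1/300},\qquad t=\lceil\kappa^2\rceil.$$
Then $\kappa\ge\log^2n$ and $t\le n^{1/100}$. Each wreath has $\rho$ edges, and each edge lies in the same number $D$ of wreaths. For distinct edges $S,S'$, let $\pi(S,S')$ be the proportion of the wreaths containing $S$ that also contain $S'$.

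\begin{lemma}\label{overlap}
Let $S$ be an edge, and let $\cF$ be a union of at most $t+1$ wreaths.
\begin{itemize}
\item[(i)] $\sum_{S'\in\cF\setminus\{S\}}\pi(S,S')=O(t/(hn))$.
\item[(ii)] If $W$ is a uniformly random wreath containing $S$ and $1\le K\le2\kappa$, then
$$\EE\big[K^{|W\cap\cF|}\,\mathbf 1\{|W\cap\cF|>110\}\big]\le n^{-5}.$$
\end{itemize}
\end{lemma}

\begin{proof}
(i) It suffices to show that a single wreath $W'$ contributes $O(1/(hn))$. Let $i=|S\cap S'|$ and $j=n-2h\ge2$. A wreath containing $S$ has at most two edges meeting $S$ in exactly $i$ vertices if $0<i<h$, and at most $j+1$ if $i=0$. By symmetry, $\pi(S,S')$ is at most this number divided by $\binom hi\binom{n-h}{h-i}$.

For $1\le i\le h-2$ this is $O(1/(hn^2))$, and $W'$ has at most $n$ edges. For $i=h-1$ it is $O(1/(hn))$. There are at most five such edges in $W'$, because any two of them share at least $h-2$ vertices.

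Finally, at most $j+1$ edges of $W'$ are disjoint from $S$. They contribute at most $(j+1)^2/\binom{h+j}j$. This is $O(h^{-2})=O(n^{-2})$ for $j=2,3$. It is also $O(n^{-2})$ for $j\ge4$, since then $\binom{h+j}j\ge\binom{n-h}4$.

(ii) First take a uniformly random cyclic order, and call a window a {\it hit} if it belongs to $\cF$. Divide the starting positions into nine intervals of length at most $n/8$. Fix one interval, and reveal the order from its beginning up to the end of some window starting in it. At least $3n/8$ vertices remain unrevealed.

A window starting $d$ positions later in the same interval contains a uniformly random set of $\min\{d,h\}\le n/8$ unrevealed vertices. For $d=1$ it is a hit with probability $O(t/n)$, since $\Delta(\cF)\le2(t+1)$. As $|\cF|\le(t+1)n$, the probability is $O(|\cF|/n^2)=O(t/n)$ for $d=2,3$, and $O(|\cF|/n^4)$ for $d\ge4$. So the conditional expected number of later hits in the interval is $O(t/n)\le n^{-0.98}$.

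The expected number of sets of $i$ hits in the interval is therefore at most $n(|\cF|/v)n^{-0.98(i-1)}$. If there are $j$ hits in all, then some interval has at least $j/9$. The wreath defined by the random order is uniform, and contains $S$ with probability at least $1/v$. Hence
$$\PP(|W\cap\cF|\ge j)\le9n|\cF|\,n^{-0.98(j/9-1)}\le n^{4-j/10}.$$
Multiply by $K^j\le n^{j/100}$ and sum over $j\ge111$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{approx}]
Start with $\cG_0=K_n^h$ and perform $\lceil v\log\kappa\rceil$ steps. At step $\tau\ge0$ put $p=p_\tau=(1-1/v)^\tau$, so that $K=1/p\le2\kappa$. Give each wreath in $\cG_\tau$ the mass $1/(Dp^{\rho-1})$. Let $m(S)$ and $m(S,S')$ be the total masses of the wreaths in $\cG_\tau$ containing $S$, and containing both $S$ and $S'$, respectively. Put
$$\gamma(S,S')=h^{1/2}\big(\pi(S,S')+n^{-5}\big).$$
Call a wreath $W\subset\cG_\tau$ {\it good} if $m(S)\le1+1/\kappa$ and $m(S,S')\le\gamma(S,S')$ for all distinct $S,S'\in W$.

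As in Lemma \ref{forest}, we take at most one action. Each good wreath is chosen with probability equal to its mass divided by $(1+1/\kappa)v$. Each edge of $\cG_\tau$ is discarded with the probability that makes its total probability of removal exactly $1/v$. Removing the chosen wreath or the discarded edge gives $\cG_{\tau+1}$. Two edges $S,S'$ are removed together with probability at most $\gamma(S,S')/v$.

Let $\cF$ be a union of at most $t+1$ wreaths. By Lemma \ref{overlap}(i), the sum of $\gamma$ over all pairs in $\cF$ is $O(t^2h^{-1/2})=o(1/\log\kappa)$. By inclusion--exclusion, $\cF$ survives a step with probability between $1-|\cF|/v$ and $1-|\cF|/v+o(1/(v\log\kappa))$. Since $v$ exceeds every fixed power of $n$, it follows that
\begin{equation}\label{indep}
(1-1/n)\,p^{|\cF|}\le\PP(\cF\subset\cG_\tau)\le2p^{|\cF|}.
\end{equation}

Fix a wreath $W_0$ and an edge $S\in W_0$. Let $W_1,\dots,W_t$ be independent uniformly random wreaths containing $S$, and put $\cF_i=W_0\cup\dots\cup W_{i-1}$. Expanding $m(S)^t$ and using (\ref{indep}) gives
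\begin{equation}\label{moment}
\EE\big[\mathbf 1\{W_0\subset\cG_\tau\}\,m(S)^t\big]\le2p^\rho\,\EE\prod_{i=1}^tK^{|W_i\cap\cF_i|-1}.
\end{equation}
By Lemma \ref{overlap}, the expectation of the $i$th factor, given the earlier wreaths, is at most
$$1+K^{110}\cdot O(t/(hn))+n^{-5}\le1+1/t.$$
So the right side of (\ref{moment}) is at most $6p^\rho$. By Markov's inequality,
$$\PP\big(W_0\subset\cG_\tau,\ m(S)>1+1/\kappa\big)\le6p^\rho(1+1/\kappa)^{-t}\le n^{-5}p^\rho.$$

For $m(S,S')$, the same expansion holds with the $i$th factor multiplied by $\mathbf 1\{S'\in W_i\}$. Its conditional expectation is then at most $K^{110}\pi(S,S')+n^{-5}\le\gamma(S,S')/2$. Hence
$$\PP\big(W_0\subset\cG_\tau,\ m(S,S')>\gamma(S,S')\big)\le2^{1-t}p^\rho\le n^{-5}p^\rho.$$
Together with (\ref{indep}), these bounds show that $W_0$ is good at step $\tau$ with probability at least $(1-2/n)p^\rho$.

There are $Dv/\rho$ wreaths in all. So the expected number of edges covered by a wreath chosen at step $\tau$ is at least $(1-2/n)p_\tau/(1+1/\kappa)$. Since $\sum_\tau p_\tau\ge(1-1/\kappa)v$, in some outcome the chosen wreaths cover at least $(1-3/\kappa)v$ edges. They are edge-disjoint, and $\kappa\ge n^{1/(300C)}$. The theorem follows with $c=1/(400C)$.
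\end{proof}

\end{document}
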